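\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}

\newcommand{\e}{\varepsilon}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cF}{\mathcal F}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\rank}{rank}

\begin{document}
\title{Cubic forms in twelve variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every cubic form with integer coefficients in at least $12$
variables has a nontrivial integer zero. Heath-Brown had obtained this for $14$
variables. The main step is a level set estimate for cubic Weyl sums, which comes
from covering most of the circle by short arcs whose denominators are products
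of two primes.
\end{abstract}

\maketitle

\section{Introduction}

A classical problem asks for the least integer $n_0$ such that, for every cubic
form $F\in\Z[x_1,\dots,x_n]$ with $n\geq n_0$, the equation
\begin{equation}\label{eq}
F(x_1,\dots,x_n)=0
\end{equation}
has a solution in $\Z^n\setminus\{0\}$. Mordell \cite{Mo} gave forms in nine
variables with no nontrivial $p$-adic zero, and the conjecture is that $n_0=10$.
Davenport \cite{D1} proved $n_0\leq16$ in 1963, and Heath-Brown \cite{HB14}
proved $n_0\leq 14$ in 2007. To our knowledge this is still the best bound. We
remove two more variables.

\begin{theorem}\label{thm1}
Every cubic form $F\in\Z[x_1,\dots,x_n]$ with $n\geq12$ has a zero in
$\Z^n\setminus\{0\}$.
\end{theorem}

More is known under extra hypotheses. Nonsingular cubic forms have a nontrivial
zero for $n\geq10$ by Heath-Brown \cite{HB10}, and satisfy the Hasse principle
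for $n\geq9$ by Hooley \cite{Ho}. Browning \cite{Br} treated forms in $13$
variables that split off a form. Birch's theorem and its refinements, such as
\cite{BP,DW,MV}, require a singular locus of large codimension. Theorem
\ref{thm1} assumes nothing about $F$. It does not reach the full conjecture: the
cases $n=10$ and $n=11$ remain open.

By setting variables equal to zero we may take $n=12$. We argue by
contradiction, and assume for the rest of the paper that
\begin{equation}\label{aniso}
n=12\qquad\text{and}\qquad F(x)\neq0\ \text{ for all }x\in\Z^n\setminus\{0\}.
\end{equation}
Fix a nonnegative $w\in C_c^\infty(\R^n)$. For large $P$ and
$\alpha\in\T=\R/\Z$, put
\[
S(\alpha)=\sum_{x\in\Z^n}w(x/P)\,e(\alpha F(x)),\qquad e(t)=e^{2\pi it}.
\]
Let $\fM$ be the set of $\alpha$ for which there are coprime integers $a,q$ with
\begin{equation}\label{major}
1\leq q\leq X,\qquad |q\alpha-a|\leq XP^{-3},\qquad\text{where } X=P^{0.98},
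\end{equation}
and let $\fm=\T\setminus\fM$. The expected contribution of $\fM$ to
$\int_\T S$ has order $P^{n-3}=P^9$. Theorem \ref{thm1} follows by standard
arguments from the next estimate.

\begin{theorem}\label{thm2}
Under the assumption \eqref{aniso}, we have
$\int_{\fm}|S(\alpha)|\,d\alpha\ll P^{9-1/100}$.
\end{theorem}

Our approach comes from the work of Hu and Li \cite{HL} on discrete restriction
for the KdV equation. They split a Weyl sum by means of a function $\Phi$ of mean
one, supported near fractions whose denominators have one large size. The sum is
small on the support of $\Phi$, and $1-\Phi$ is controlled by Ramanujan sums.
Choosing the size of the denominators according to the height $\lambda$ then
bounds the level set at height $\lambda$. A function of the same kind underlies
Jutila's circle method \cite{J}.

The point for us is that in this argument one may \emph{choose} the
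denominators, whereas in \cite{D1,HB14} they are supplied by Dirichlet's theorem.
We take them of the form $\ell p$, with $\ell<P<p$ both prime. Differencing along
multiples of $\ell$ removes the modulus $\ell$, and averaging over the numerator
modulo $\ell$ gains a further factor $\ell$ in mean square. What is left is a
quadratic sum modulo $p$. For all but $O(1)$ primes $p$ its matrix has the same
rank modulo $p$ as over $\Q$, and then Weil's bound applies to the average over
the numerator modulo $p$. The few other primes are treated by Davenport's
method. No information on the singular locus of $F$ is needed.

Several of these steps have precedents. Factorable moduli were used in Jutila's
method by Munshi \cite{Mu} and Xi \cite{Xi}. The $q$-analogue of van der Corput
differencing was applied to forms, and to cubic Weyl sums, by Heath-Brown
\cite{HB94,HBW}. The combination of van der Corput differencing with Davenport's
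lemmas is from \cite{HB14}, and our gain of $\ell$ is an analogue of the gain
from averaging over short intervals in that paper. Marmon and Vishe \cite{MV}
combined differencing with a Kloosterman refinement. For the average over $p$,
compare the treatments of the singular series in \cite{HB14,Be}.

We write $|x|=\max|x_i|$, $e_q(t)=e(t/q)$, and $\|t\|$ for the distance from $t$
to $\Z$. Implied constants may depend on $F$, $w$ and $\e>0$. Let $M(y)$ be the
Hessian matrix of $F$ at $y$. It is symmetric, its entries are integral linear
forms in $y$, and
\begin{gather}
M(y)y=2\nabla F(y),\qquad y^TM(y)y=6F(y),\label{euler}\\
F(x+y)-F(x)=\tfrac12x^TM(y)x+x\cdot\nabla F(y)+F(y).\label{taylor}
\end{gather}

\section{Proof of Theorem \ref{thm2}}

For $\lambda>0$ we consider the level set
\[
E_\lambda=\{\alpha\in\T:|S(\alpha)|>\lambda\}.
\]
Let $K$ be a parameter with
\begin{equation}\label{rangeK}
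P^{3/61}\leq K\leq P^{1/17}.
\end{equation}
Let $\cF_K\subset\T$ be the set of reduced fractions with denominator $\ell p$,
where $\ell$ and $p$ are primes satisfying
\begin{equation}\label{primes}
K^{11}<\ell\leq2K^{11},\qquad K^{24}<p\leq 2K^{24}.
\end{equation}
Note that $\ell<P<p$. Chebyshev's estimate gives
\begin{equation}\label{sizeF}
|\cF_K|\gg K^{70}(\log P)^{-2}.
\end{equation}
Define
\[
\Phi(\alpha)=\frac{P^3}{2|\cF_K|}\,
\#\{\theta\in\cF_K:\|\alpha-\theta\|\leq P^{-3}\}.
\]
The following lemma is Jutila's \cite{J}. The bound for the Fourier coefficients
in its proof corresponds to the one in \cite[Section 2]{HL}.

\begin{lemma}\label{lemPhi}
We have $\int_\T|1-\Phi|^2\ll P^{3+\e}K^{-70}$.
\end{lemma}

\begin{proof}
Clearly $\widehat\Phi(0)=1$. For $m\neq0$,
\[
\widehat\Phi(m)=\frac{1}{|\cF_K|}\,\frac{\sin(2\pi mP^{-3})}{2\pi mP^{-3}}
\sum_{\ell,p}c_{\ell p}(m),
\]
where $c_q$ is the Ramanujan sum. Since $|c_q(m)|\leq(q,m)$, the last sum is at
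most $\sum_{q\leq4K^{35}}(q,m)\leq4K^{35}d(m)$ in absolute value, where $d$ is
the divisor function. By \eqref{sizeF} and Parseval's identity,
\[
\int_\T|1-\Phi|^2\ll\frac{(\log P)^4}{K^{70}}\sum_{m\geq1}d(m)^2
\min\Big(1,\frac{P^6}{m^2}\Big)\ll\frac{P^{3+\e}}{K^{70}}.\qedhere
\]
\end{proof}

We need two estimates for $S$. The first is the heart of the paper.

\begin{proposition}\label{prop1}
If $K$ satisfies \eqref{rangeK} and $|z|\leq P^{-3}$, then
\[
\sum_{\theta\in\cF_K}|S(\theta+z)|^2\ll P^{12}K^{191}.
\]
\end{proposition}

\begin{proposition}\label{prop2}
For $\alpha\in\fm$ we have $|S(\alpha)|\ll P^{10.08}$.
\end{proposition}

They are proved in Sections \ref{secP1} and \ref{secP2}. Proposition
\ref{prop1} yields the level set estimate.

\begin{theorem}\label{thmLevel}
For every $\lambda>0$ and every $K$ satisfying \eqref{rangeK},
\begin{equation}\label{level}
|E_\lambda|\ll P^\e\Big(\frac{P^{12}K^{121}}{\lambda^2}+\frac{P^3}{K^{70}}\Big).
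\end{equation}
\end{theorem}

\begin{proof}
Separating the points of $E_\lambda$ where $\Phi\geq1/2$ from the others, we get
\[
|E_\lambda|\leq\frac{2}{\lambda^2}\int_\T|S|^2\Phi+4\int_\T|1-\Phi|^2.
\]
Lemma \ref{lemPhi} bounds the second integral. By Proposition \ref{prop1} and
\eqref{sizeF}, the first is
\[
\frac{P^3}{2|\cF_K|}\int_{-P^{-3}}^{P^{-3}}\sum_{\theta\in\cF_K}
|S(\theta+z)|^2\,dz\ll P^{12+\e}K^{121}.\qedhere
\]
\end{proof}

\begin{corollary}\label{cor}
Let $\lambda_0=P^{561/61}$. Then
\begin{align}
|E_\lambda|&\ll P^{1095/61+\e}\lambda^{-2}&&\text{for }0<\lambda\leq\lambda_0,
\label{low}\\
|E_\lambda|&\ll P^{1203/191+\e}\lambda^{-140/191}
&&\text{for }\lambda_0\leq\lambda\leq P^{172/17}.\label{high}
\end{align}
\end{corollary}

\begin{proof}
The two terms in \eqref{level} are equal when $K^{191}=\lambda^2P^{-9}$. This
value of $K$ satisfies \eqref{rangeK} exactly when
$\lambda_0\leq\lambda\leq P^{172/17}$, and it gives \eqref{high}. For
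$\lambda\leq\lambda_0$ take $K=P^{3/61}$. Then the first term is the larger one,
and we obtain \eqref{low}.
\end{proof}

We can now prove Theorem \ref{thm2}. By Proposition \ref{prop2} there is
$\lambda_1\asymp P^{10.08}$ such that $|S|\leq\lambda_1$ on $\fm$. Since
$561/61<10.08<172/17$, we have $\lambda_0<\lambda_1<P^{172/17}$ for large $P$,
and
\[
\int_\fm|S|\leq\int_0^{\lambda_0}|E_\lambda|\,d\lambda
+\int_{\lambda_0}^{\lambda_1}|E_\lambda|\,d\lambda.
\]
By \eqref{low} and the bound $|E_\lambda|\leq1$, the first integral is
\[
\ll P^{1095/122+\e}=P^{9-3/122+\e}.
\]
By \eqref{high}, the second is
\[
\ll P^{1203/191+\e}\lambda_1^{51/191}\ll P^{9-1.92/191+\e}.
\]
Both $3/122$ and $1.92/191$ exceed $1/100$, so Theorem \ref{thm2} follows.

\section{The major arcs and the proof of Theorem \ref{thm1}}

\begin{lemma}\label{lemLocal}
The form $F$ has a nonsingular zero over $\R$ and over every $\Q_p$.
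\end{lemma}

\begin{proof}
A nontrivial zero $y$ exists over $\R$ because the degree is odd. It exists over
$\Q_p$ because every $p$-adic cubic form in at least ten variables has one
\cite{Le}. Suppose that $\nabla F(y)=0$. By \eqref{aniso} and \eqref{euler}, the
linear map $M$ is injective on $\Q^n$, hence also after extending scalars. So
$M(y)\neq0$, and we can choose $x$ with $x^TM(y)x\neq0$. By \eqref{taylor},
\[
F(x+ty)=F(x)+\tfrac12t\,x^TM(y)x.
\]
This has a simple root $t$, and then $x+ty$ is a nonsingular zero.
\end{proof}

Let $\xi$ be a nonsingular real zero. Choose $w$ with $w(\xi)>0$, supported in a
ball on which some partial derivative $\partial_jF$ does not vanish. This ball
does not contain the origin, so \eqref{aniso} gives
\begin{equation}\label{zero}
\int_\T S(\alpha)\,d\alpha=\sum_{F(x)=0}w(x/P)=0.
\end{equation}
Put
\[
I(\gamma)=\int_{\R^n}w(u)e(\gamma F(u))\,du,\qquad
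S_{a,q}=\sum_{x\bmod q}e_q(aF(x)).
\]
Using $F(u)$ as a coordinate in place of $u_j$, we find
$I(\gamma)=\int\rho(t)e(\gamma t)\,dt$ with $\rho\in C_c^\infty(\R)$ and
$\rho(0)>0$. Thus $I$ is a Schwartz function, and
$\mathfrak J=\int_\R I=\rho(0)>0$.

\begin{lemma}\label{lemPoisson}
If $1\leq q\leq2P^{0.99}$ and $q|z|\leq2P^{-2.01}$, then
\[
S(a/q+z)=P^{12}q^{-12}S_{a,q}I(P^3z)+O(1).
\]
\end{lemma}

\begin{proof}
By Poisson summation, $S(a/q+z)$ equals
\[
\frac{P^n}{q^n}\sum_{v\in\Z^n}\ \sum_{x\bmod q}e_q(aF(x)+v\cdot x)
\int w(u)\,e\big(P^3zF(u)-Pq^{-1}v\cdot u\big)\,du.
\]
The term $v=0$ is the main term. For $v\neq0$ let $\Omega=P|v|/q$. Then
$\Omega\geq\frac12P^{0.01}|v|$ and $|P^3z|\leq2P^{-0.01}\Omega$. Repeated
integration by parts shows that the integral is $O_N(\Omega^{-N})$ for every $N$.
Hence these terms contribute $O(1)$.
\end{proof}

Let $A(q)=q^{-12}\sum_{a}S_{a,q}$, where $a$ runs over the reduced residues
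modulo $q$. The absolute convergence in the next lemma is known
\cite{HB14,Be}, but it also follows quickly from Theorem \ref{thm2}.

\begin{lemma}\label{lemSeries}
The series $\mathfrak S=\sum_{q\geq1}A(q)$ converges absolutely, and
$\mathfrak S>0$.
\end{lemma}

\begin{proof}
Choose $c\in(0,1]$ such that $|I(\gamma)|\geq I(0)/2$ for $|\gamma|\leq c$. Given
a large $R$, define $P$ by $P^{0.99}=R$. The arcs
\[
|\alpha-a/q|\leq cP^{-3},\qquad R<q\leq2R,\quad (a,q)=1,
\]
are disjoint. They lie in $\fm$, because for $q'\leq X$ and any integer $a'$
their points satisfy $|q'\alpha-a'|\geq1/q-q'P^{-3}>XP^{-3}$. Lemma
\ref{lemPoisson} and Theorem \ref{thm2} therefore give
\[
P^9\sum_{R<q\leq2R}|A(q)|\ll1+\int_\fm|S|\ll P^9R^{-1/99}.
\]
This proves absolute convergence. Since $A$ is multiplicative, $\mathfrak S$ is
the absolutely convergent product over the primes of
\[
\sum_{k\geq0}A(p^k)=\lim_{k\to\infty}p^{-11k}\,
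\#\{x\bmod p^k:F(x)\equiv0\bmod p^k\}.
\]
Each factor is positive by Lemma \ref{lemLocal} and Hensel's lemma.
\end{proof}

The arcs \eqref{major} are disjoint, and Lemma \ref{lemPoisson} applies on each
of them. By dominated convergence,
\[
\int_\fM S=P^9\sum_{q\leq X}A(q)\int_{|\gamma|\leq X/q}I(\gamma)\,d\gamma+O(1)
=(\mathfrak S\mathfrak J+o(1))P^9.
\]
Together with Theorem \ref{thm2}, this shows that $\int_\T S\neq0$ for large $P$,
contrary to \eqref{zero}. So Theorem \ref{thm1} is proved, subject to
Propositions \ref{prop1} and \ref{prop2}.

\section{Estimates for quadratic sums}

The first two lemmas are due to Davenport \cite{D1,D2}. We include a proof of the
first, as we use it without a factor $H^\e$.

\begin{lemma}\label{lemRank}
For $0\leq r\leq n$ and $H\geq1$, the number of $h\in\Z^n$ with $|h|\leq H$ and
$\rank M(h)=r$ is $O(H^r)$.
\end{lemma}

\begin{proof}
Let $\Sigma$ be the set of all $h\in\Z^n$ with $\rank M(h)=r$. A fixed variety of
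dimension at most $r$ has $O(H^r)$ integer points with $|h|\leq H$. So it is
enough to rule out an irreducible component $V$ of the Zariski closure of
$\Sigma$ in $\mathbb C^n$ with $\dim V>r$.

The set $\Sigma\cap V$ is Zariski dense in such a $V$. Hence $V$ is defined over
$\Q$ and has a smooth point $h\in\Sigma$. The tangent space of $V$ at $h$ and the
kernel of $M(h)$ are rational subspaces whose dimensions add up to more than $n$.
They therefore contain a common vector $y\in\Z^n\setminus\{0\}$.

Take a holomorphic arc $h(s)$ in $V$ with $h(0)=h$ and $h'(0)=y$. The rank of $M$
is at most $r$ on $V$, so it equals $r$ near $h$. Thus there is a holomorphic
$y(s)$ with $y(0)=y$ and $M(h(s))y(s)=0$ for small $s$. Differentiating at $s=0$
gives $M(y)y+M(h)y'(0)=0$. Multiplying on the left by $y^T$, we obtain
$6F(y)=0$, which contradicts \eqref{aniso}.
\end{proof}

For a real symmetric $n\times n$ matrix $L$, let $N_L(Y,\delta)$ be the number of
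$y\in\Z^n$ with $|y|\leq Y$ and $\|(Ly)_i\|\leq\delta$ for all $i$. The next
statement is the shrinking lemma \cite[Lemma 12.6]{D2}, in the form recorded in
\cite[Lemma 2.2]{BP}.

\begin{lemma}\label{lemShrink}
For $1\leq Y\leq P$ we have $N_L(P,P^{-1})\ll_n(P/Y)^nN_L(Y,YP^{-2})$.
\end{lemma}

By a \emph{weight} we mean a function $W\in C_c^\infty(\R^n)$ whose support, and
whose derivatives of each order, are bounded in terms of $F$ and $w$ only. Fix
$c_0\geq1$ such that $|M(h)y|\leq c_0|h||y|$ for all $h,y$. The following
estimate is in substance that of \cite{HB14}.

\begin{lemma}\label{lemQuad}
Let $W$ be a weight. Let $h\in\Z^n$ satisfy $|h|\leq H$ and $\rank M(h)=r$, and
let $1\leq Y\leq P$. Suppose that $\beta\in\R$ satisfies
\begin{equation}\label{dioph}
\|\beta m\|>YP^{-2}\qquad\text{for all integers }1\leq m\leq c_0HY.
\end{equation}
Then, uniformly in $\vartheta\in\R^n$,
\[
\sum_{x\in\Z^n}W(x/P)\,e\big(\tfrac12\beta\,x^TM(h)x+\vartheta\cdot x\big)
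\ll P^nY^{-r/2}.
\]
\end{lemma}

\begin{proof}
Call the sum $U$, and put $L=\beta M(h)$. Squaring and applying Poisson summation
in $x$, we get
\begin{align*}
|U|^2&\leq\sum_{|y|\ll P}\Big|\sum_xW\Big(\frac{x+y}P\Big)
\overline{W\Big(\frac xP\Big)}e(x\cdot Ly)\Big|\\
&\ll P^n\sum_{|y|\ll P}\prod_{i=1}^n\big(1+P\|(Ly)_i\|\big)^{-2}.
\end{align*}
Divide the range of $y$ into $O(1)$ cubes of side $P$, and divide $\T^n$ into
cells of side $1/\lceil P\rceil$. By taking differences, we see that at most
$N_L(P,P^{-1})$ vectors $y$ in a given cube have $Ly$ in a given cell. Summing
over the cells and using Lemma \ref{lemShrink},
\[
|U|^2\ll P^nN_L(P,P^{-1})\ll P^{2n}Y^{-n}N_L(Y,YP^{-2}).
\]
If $y$ is counted on the right, then the entries of $M(h)y$ are integers of
absolute value at most $c_0HY$, and \eqref{dioph} forces them to vanish. There
are $O(Y^{n-r})$ such $y$, which proves the lemma.
\end{proof}

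Quadratic sums will arise from differencing. Given positive integers $\ell,H$ and
a finitely supported function $\psi$ on $\Z^n$, set
\begin{equation}\label{defPsi}
\Psi(x)=H^{-n}\sum_{h\in\{1,\dots,H\}^n}\psi(x+\ell h),\qquad
T(h)=\sum_{x\in\Z^n}\psi(x+\ell h)\overline{\psi(x)}.
\end{equation}
Then $\psi$ and $\Psi$ have the same sum over every residue class modulo $\ell$.
Moreover,
\begin{equation}\label{vdC}
\sum_{x\in\Z^n}|\Psi(x)|^2=H^{-n}\sum_{|h|<H}\nu(h)T(h),\qquad
\nu(h)=\prod_{i=1}^n\Big(1-\frac{|h_i|}H\Big).
\end{equation}

\section{Proof of Proposition \ref{prop1}}\label{secP1}

Every element of $\cF_K$ has the form $b/\ell+a/p$, with $\ell,p$ as in
\eqref{primes}, $1\leq b<\ell$ and $1\leq a<p$. Fix $\ell$ and $z$. Let
$H=\lfloor PK^{-11}\rfloor$, and for each $p$ and $a$ put
\[
\psi(x)=w(x/P)\,e(zF(x))\,e_p(aF(x)).
\]
Define $\Psi$ and $T(h)=T_{p,a}(h)$ by \eqref{defPsi}. Since $\ell H\leq2P$, the
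function $\Psi$ is supported in a cube $|x|\ll P$. By Parseval's identity modulo
$\ell$,
\[
\sum_{b\bmod\ell}\Big|S\Big(\frac b\ell+\frac ap+z\Big)\Big|^2
=\ell\sum_{c\bmod\ell}\Big|\sum_{F(x)\equiv c\bmod\ell}\Psi(x)\Big|^2.
\]
Here we could replace $\psi$ by $\Psi$ because the inner sum is over a union of
residue classes modulo $\ell$. As $\ell$ is large, $F-c$ is a nonzero polynomial
modulo $\ell$, so it has at most $3\ell^{n-1}$ zeros modulo $\ell$. As $\ell<P$,
the inner sum therefore has $O(P^n/\ell)$ nonzero terms. The Cauchy--Schwarz
inequality bounds the right side by $O\big(P^n\sum_x|\Psi(x)|^2\big)$. We insert
\eqref{vdC} and sum over $a$ before taking absolute values. This gives
\begin{equation}\label{reduce}
\sum_p\sum_{a=1}^{p-1}\sum_{b\bmod\ell}
\Big|S\Big(\frac b\ell+\frac ap+z\Big)\Big|^2
\ll\frac{P^n}{H^n}\sum_{|h|<H}D(h),
\end{equation}
where
\[
D(h)=\sum_p\Big|\sum_{a=1}^{p-1}T_{p,a}(h)\Big|.
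\]
We claim that
\begin{equation}\label{claim}
D(h)\ll P^nK^{48}H^{-r},\qquad r=\rank M(h).
\end{equation}
Granting this, Lemma \ref{lemRank} shows that \eqref{reduce} is
$O(P^{2n}H^{-n}K^{48})=O(P^{12}K^{180})$. Summing over the $O(K^{11})$ values of
$\ell$ proves Proposition \ref{prop1}.

For $h=0$ the claim is trivial, so let $h\neq0$. Then $F(h)\neq0$ by
\eqref{aniso}, and $r\geq1$ by \eqref{euler}. Fix a nonzero $r\times r$ minor
$\Delta(h)$ of $M(h)$. We can write
\[
T_{p,a}(h)=\sum_xW(x/P)\,e_p(ag(x)),\qquad g(x)=F(x+\ell h)-F(x),
\]
where, with $k=\ell h/P$,
\[
W(u)=w(u+k)\,w(u)\,e\big(zP^3(F(u+k)-F(u))\big).
\]
Since $|k|\leq2$ and $|z|P^3\leq1$, this is a weight. It does not depend on $p$
or $a$. We divide the primes $p$ into two cases:
\begin{gather}
p\nmid\Delta(h)F(h);\label{case1}\\
p\mid\Delta(h)F(h).\label{case2}
\end{gather}

\subsection{Case \eqref{case1}}
By Poisson summation,
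\[
T_{p,a}(h)=\frac{P^n}{p^n}\sum_{v\in\Z^n}\widehat W\Big(\frac{Pv}p\Big)G(a,v),
\qquad G(a,v)=\sum_{x\bmod p}e_p(ag(x)+v\cdot x).
\]
Completing the square in \eqref{taylor} with the help of \eqref{euler}, we find
\[
g(x)=\frac\ell2\Big(x+\frac{\ell h}2\Big)^TM(h)\Big(x+\frac{\ell h}2\Big)
+\frac{\ell^3F(h)}4 .
\]
We read this identity modulo the odd prime $p\neq\ell$. By \eqref{case1}, the
matrix $M(h)$ has rank $r$ modulo $p$, and $A=\overline4\ell^3F(h)$ is nonzero
modulo $p$. The bar denotes the inverse modulo $p$.

Let $\Lambda$ be the set of $v\in\Z^n$ whose reduction lies in the image of
$M(h)$ modulo $p$. Summing along the kernel shows that $G(a,v)=0$ unless
$v\in\Lambda$. For $v\in\Lambda$ we diagonalize the quadratic form and evaluate
$r$ Gauss sums. The result is
\[
G(a,v)=\omega(v)\,p^{n-r/2}\Big(\frac ap\Big)^re_p\big(aA+\overline aB(v)\big),
\]
where $\big(\frac ap\big)$ is the Legendre symbol, $|\omega(v)|=1$, and neither
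$\omega(v)$ nor $B(v)$ depends on $a$. The sum over $a$ is thus a Kloosterman or
Sali\'e sum, or a Ramanujan or Gauss sum if $p\mid B(v)$. As $p\nmid A$, the
bounds of Weil and Sali\'e \cite[Chapters 11 and 12]{IK} give in every case
\[
\Big|\sum_{a=1}^{p-1}G(a,v)\Big|\leq2p^{n-r/2+1/2}.
\]

An $r$-dimensional subspace of $\mathbb F_p^n$ is a graph over some $r$ of the
coordinates. Since $1<p/P<p$, any cube of side $p/P$ contains $O((p/P)^r)$ points
of $\Lambda$. The rapid decay of $\widehat W$ then gives
$\sum_{v\in\Lambda}|\widehat W(Pv/p)|\ll(p/P)^r$. Hence, using $r\leq12$,
\[
\Big|\sum_{a=1}^{p-1}T_{p,a}(h)\Big|\ll P^np^{1/2}\Big(\frac{p^{1/2}}P\Big)^r
\ll P^nK^{12}\Big(\frac KH\Big)^r\leq P^nK^{24}H^{-r}.
\]
There are $O(K^{24})$ primes $p$, so their total contribution agrees with
\eqref{claim}.

\subsection{Case \eqref{case2}}
The integer $\Delta(h)F(h)$ is nonzero and is $O(P^{15})$, while $p>P$. So this
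case contains only $O(1)$ primes. For them we apply Lemma \ref{lemQuad} with
\[
\beta=\frac{a\ell}p,\qquad Y=\frac{H^2}{c_0K^4}\asymp\frac{P^2}{K^{26}}.
\]
By \eqref{rangeK} we have $1\leq Y\leq P$ for large $P$, and also
\[
c_0HY\leq P^3K^{-37}\leq K^{24}<p,\qquad YP^{-2}\leq K^{-26}<1/p.
\]
As $p\nmid a\ell$, these inequalities imply \eqref{dioph}. By \eqref{taylor}, the
polynomial $ag(x)/p$ has quadratic part $\frac12\beta\,x^TM(h)x$. Therefore
\[
|T_{p,a}(h)|\ll P^n\Big(\frac{K^2}H\Big)^r\leq P^nK^{24}H^{-r}.
\]
Summing over the $O(K^{24})$ values of $a$ and the $O(1)$ primes, we again obtain
the bound in \eqref{claim}. This proves the claim, and with it Proposition
\ref{prop1}.

\section{Proof of Proposition \ref{prop2}}\label{secP2}

Let $\alpha\in\fm$, and now take $H=\lfloor P^{0.32}\rfloor$. We first find an
integer $\ell$ with $1\leq\ell\leq P/H$ such that
\begin{equation}\label{goodl}
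\|\ell m\alpha\|>H^2P^{-2}\qquad\text{for all integers }1\leq m\leq c_0H^3.
\end{equation}
If $\ell=1$ fails, there are coprime integers $a,q$ with
$1\leq q\leq c_0H^3\leq X$ and
\[
\phi:=|q\alpha-a|\leq H^2P^{-2}.
\]
Since $\alpha\in\fm$, we also have $\phi>XP^{-3}$. Thus the number
$J=P^{0.01}H^2P^{-2}/\phi$ lies between $P^{0.01}$ and $P^{0.67}$. At most $100$
primes larger than $P^{0.01}$ divide $q$, so there is a prime $\ell\nmid q$ with
$J<\ell\leq2J\leq P/H$. For $1\leq m\leq c_0H^3$ we have
\[
\ell m\alpha=\frac{\ell ma}q\pm\frac{\ell m\phi}q,\qquad
\ell m\phi\leq2c_0P^{0.01}H^5P^{-2}\leq\frac12.
\]
If $q\nmid m$, it follows that $\|\ell m\alpha\|\geq1/(2q)>H^2P^{-2}$. If
$q\mid m$, then $\|\ell m\alpha\|=\ell m\phi/q\geq\ell\phi>H^2P^{-2}$. So
\eqref{goodl} holds.

Apply \eqref{defPsi} with this $\ell$ and with $\psi(x)=w(x/P)e(\alpha F(x))$.
Then $S(\alpha)=\sum_x\Psi(x)$, and $\Psi$ is supported in $|x|\ll P$. By the
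Cauchy--Schwarz inequality and \eqref{vdC},
\[
|S(\alpha)|^2\ll\frac{P^n}{H^n}\sum_{|h|<H}|T(h)|.
\]
Up to a factor of modulus one, $T(h)$ is a sum of the type in Lemma
\ref{lemQuad}, with $\beta=\ell\alpha$ and $W(u)=w(u+\ell h/P)w(u)$. For $Y=H^2$,
the condition \eqref{dioph} is exactly \eqref{goodl}. Hence
$|T(h)|\ll P^nH^{-r}$, where $r=\rank M(h)$. Lemma \ref{lemRank} now gives
$|S(\alpha)|^2\ll P^{24}H^{-12}$, that is, $|S(\alpha)|\ll P^{10.08}$. This
proves Proposition \ref{prop2} and completes the proofs of Theorems \ref{thm2}
and \ref{thm1}.

\end{document}
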